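\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bB}{\mathbf B}
\newcommand{\bE}{\mathbf E}
\newcommand{\bM}{\mathbf M}
\newcommand{\bV}{\mathbf V}

\title{Polarised varieties in every positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
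Birkar proved, in characteristic zero, that a bounded multiple of a nef and big Weil divisor $N$ on an $\epsilon$-lc variety $X$ defines a birational map if $N-K_X$ is pseudo-effective. We prove this in every characteristic $p>0$ and every dimension $d$, with a bound depending only on $d,p,\epsilon$, provided that $N+K_X$ is also pseudo-effective. In characteristic zero the latter condition always holds for a bounded multiple of $N$.

As special cases we obtain effective birationality in characteristic $p$ for $\epsilon$-lc varieties with big canonical divisor, for $\epsilon$-lc weak Fano varieties, and for big Weil divisors on $\epsilon$-lc Calabi-Yau varieties. We do not assume resolution of singularities, the minimal model program, or any Frobenius splitting.
\end{abstract}

\maketitle
\tableofcontents

\section{\bf Introduction}

Unless we say otherwise, varieties are defined over an algebraically closed field $k$ of characteristic $p>0$. An \emph{integral divisor} is a Weil divisor with coefficients in $\Z$. No bound on its Cartier index is assumed.\\

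Every big divisor $N$ on a projective variety $X$ has a multiple which defines a birational map, and one would like to know what controls this multiple. In characteristic zero, Birkar \cite[Theorem 1.1]{B} showed that if $X$ is $\epsilon$-lc, $N$ is nef, big and integral, and $N-K_X$ is pseudo-effective, then the multiple is bounded in terms of $\dim X$ and $\epsilon$. This followed work on the cases $N=K_X$ \cite{HM,Ta,Ts,HMX} and $N=-K_X$ \cite{Bc}. For quantitative results in characteristic zero see \cite{Zhu,Han,BDY}.

Birkar's proof uses vanishing theorems and generic smoothness, which fail in characteristic $p$, as well as resolution of singularities and the minimal model program, which are open there in higher dimension. The results in the literature on positive characteristic that are closest to ours restrict the dimension or assume Frobenius splitting. Ekedahl \cite{E} treats pluricanonical systems on surfaces, and Zhang \cite{Zha} those on certain threefolds. J.~Liu and X.~Jiang prove boundedness of $\epsilon$-lc Fano threefolds in large characteristic, see \cite{Jiang}. Luo \cite{Luo} bounds Fano varieties whose global $F$-signature is bounded from below. In this paper both the dimension and the characteristic are arbitrary.\\

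{\textbf{\sffamily Birational boundedness for nef and big integral divisors.}}
Our main result is the following.

\begin{thm}\label{t-main}
Let $d$ be a natural number, $p$ a prime, and $\epsilon$ a positive real number. There is a natural number $m$, depending only on $d,p,\epsilon$, with the following property. Suppose that
\begin{itemize}
\item $X$ is a projective $\epsilon$-lc variety of dimension $d$ in characteristic $p$,
\item $N$ is a nef and big integral divisor on $X$, and
\item $N-K_X$ and $N+K_X$ are pseudo-effective.
\end{itemize}
Then $|m'N+L|$ and $|K_X+m'N+L|$ define birational maps for every integer $m'\ge m$ and every pseudo-effective integral divisor $L$.
\end{thm}

Read in characteristic zero, this statement is equivalent to \cite[Theorem 1.1]{B}, since there $K_X+lN$ is big for a bounded $l$ \cite[Lemma 4.11]{B}. That lemma rests on the minimal model program and on boundedness of Fano varieties \cite{BAB}. We have not been able to remove the condition on $N+K_X$ in characteristic $p$, see \ref{ss-rem}.

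The theorem follows from a statement which needs no upper bound on $K_X$, and which does not need nefness when $K_X$ is pseudo-effective (compare \cite[Corollary 1.2]{B}).

\begin{thm}\label{t-general}
Let $d$ be a natural number, $p$ a prime, and $\epsilon$ a positive real number. There is a natural number $m$, depending only on $d,p,\epsilon$, with the following property. Suppose that
\begin{itemize}
\item $X$ is a projective $\epsilon$-lc variety of dimension $d$ in characteristic $p$,
\item $N$ is a big $\Q$-Cartier integral divisor on $X$, and
\item either $K_X$ is pseudo-effective, or $N$ is nef and $K_X+N$ is pseudo-effective.
\end{itemize}
Then $|K_X+D|$ defines a birational map for every integral divisor $D$ such that $D-m(K_X+2N)$ is pseudo-effective.
\end{thm}

\medskip
{\textbf{\sffamily General type, Fano and Calabi-Yau varieties.}}
In the three classical situations the conditions on $N\pm K_X$ are automatic.

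\begin{cor}\label{c-three}
Let $d$ be a natural number, $p$ a prime, and $\epsilon$ a positive real number. There is a natural number $m$, depending only on $d,p,\epsilon$, with the following property. Let $X$ be a projective $\epsilon$-lc variety of dimension $d$ in characteristic $p$, and suppose that
\begin{enumerate}
\item $N=K_X$ is big, or
\item $N=-K_X$ is nef and big, or
\item $K_X\equiv 0$ and $N$ is a big $\Q$-Cartier integral divisor.
\end{enumerate}
Then $|m'N|$ defines a birational map for every $m'\ge m$, and $\vol(N)\ge m^{-d}$.
\end{cor}

For smooth $X$, case (1) is the theorem of Hacon--M\textsuperscript{c}Kernan, Takayama and Tsuji in characteristic $p$.\\

{\textbf{\sffamily Plan of the paper.}}
Section 2 contains the material we need on Cartier maps and valuations. In Section 3 we construct a fibration with bounded generic fibre. In Section 4 we approximate real valuations by Abhyankar ones. Section 5 proves two theorems on valuations by a joint induction, and Section 6 deduces the results above. Section 7 discusses what is left open.\\

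{\textbf{\sffamily Sketch of the proof.}}
We filter the ring $R=\bigoplus H^0(aN+bK_X)$ by $|a|+|b|$. The Cartier operator acts on $R$ and sends degree $j$ to degree at most $j/p+1$. Suppose the fraction field of $R$ is generated only in a very large degree $m$. We show that there is then a divisorial valuation, of size $O(1/m)$ on $R$, whose log discrepancy with respect to the Cartier operator is at most zero (Theorem \ref{t-thin}). It restricts to a divisor over $X$ of log discrepancy $O(1/m)$.

To find it we study linear relations among sections over the field of $p^e$-th powers. These cut out a fibration whose generic fibre is bounded at the scale $m$ and whose base is large. On an ultraproduct of these fibres we find a real valuation of the required kind. A log resolution would now turn it into a divisorial one. Our substitute is Theorem \ref{t-abh}: a real valuation can be replaced by an Abhyankar valuation, keeping finitely many values and not increasing the log discrepancy. Its proof applies Theorem \ref{t-thin} to graded rings of valuations, which is why the two are proved together.

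Several ingredients have well-known antecedents. Log discrepancies of Cartier maps are studied by Canton \cite{Ca}, and the related K\"ahler seminorm by Temkin \cite{Te}. Producing adjoint sections from Frobenius jets is the method of Musta\c{t}\u{a}--Schwede \cite{MS}. Finite-dimensional spaces stable under Cartier operators appear in Christol's theorem \cite{Ch}. That small local positivity forces a fibration is a theme of Hwang--Keum \cite{HK}. The proof of Lemma \ref{l-semival} follows Berkovich's proof that the spectrum of a Banach ring is non-empty \cite{Be}. In characteristic zero, the role of Theorem \ref{t-abh} is played by retraction to a log resolution \cite{JM}.

\section{\bf Preliminaries}

The letters $q,q',q_0,q_1,Q$ denote powers of $p$, and $q=p^e$.

\subsection{Divisors and singularities}
Let $X$ be a normal projective variety. A Weil $\Q$-divisor is \emph{big} if it is $\Q$-linearly equivalent to the sum of an ample and an effective $\Q$-divisor. It is \emph{pseudo-effective} if its sum with every ample $\Q$-divisor is big. Nef divisors are $\Q$-Cartier by definition. We say $X$ is \emph{$\epsilon$-lc} if $K_X$ is $\Q$-Cartier and the log discrepancy $a(E,X)$ is at least $\epsilon$ for every prime divisor $E$ on every normal birational model of $X$.

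\subsection{Components}
Let $\kappa$ be a field with $[\kappa:\kappa^p]<\infty$. A \emph{function field} $M/\kappa$ is a finitely generated extension. Its \emph{$p$-rank} is the number $r$ with $[M:M^p]=p^r$. It equals the $p$-rank of $\kappa$ plus $\trdeg(M/\kappa)$. Every set of generators of the field $M$ contains a $p$-basis. Given a $p$-basis $y=(y_1,\dots,y_r)$, each $g\in M$ has a unique expansion
$$
g=\sum_I g_I^q\,y^I,\qquad I\in\{0,\dots,q-1\}^r,\quad g_I\in M .
$$
We call the $g_I$ the \emph{$q$-components} of $g$. The $q'$-components of the $q$-components are the $qq'$-components. For additive subgroups $U,U'$ of a field, $UU'$ is the group generated by the products, and $U^{(j)}$ is the $j$-fold product of $U$.

\subsection{Cartier maps and weights}\label{ss-weight}
A \emph{Cartier map} is a non-zero additive map $\phi\colon M\to M$ with $\phi(a^pb)=a\phi(b)$. An example is the map $\phi_y$ taking $g$ to its $p$-component of index $(p-1,\dots,p-1)$. Every Cartier map has the form $\phi=\phi_y(\gamma\,\cdot)$ with $\gamma\in M^*$.

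Valuations of $M/\kappa$ are trivial on $\kappa$, and they are real valued unless we indicate otherwise. The \emph{weight} of a valuation $\nu$ is
$$
A_\phi(\nu)=\frac1{p-1}\sup\{\nu(g)\mid \phi(g)=1\}\in\R\cup\{\infty\}.
$$
For each $e\ge1$ we have
\begin{equation}\label{e-weight}
A_\phi(\nu)\le a\iff \nu(\phi^e(g))+a\ge\frac{\nu(g)+a}{q}\ \text{ for all } g\in M .
\end{equation}
For $e=1$ divide $g$ by $\phi(g)^p$. In general, iterate for one direction; for the other note that $\phi(g)=1$ implies $\phi^e(g^{(q-1)/(p-1)})=1$. With $\phi=\phi_y(\gamma\,\cdot)$ we also have
\begin{equation}\label{e-twist}
A_\phi(\nu)=A_{\phi_y}(\nu)-\frac{\nu(\gamma)}{p-1},\qquad A_{\phi_y}(\nu)\ge\sum_j\nu(y_j).
\end{equation}
We say $y$ is \emph{orthogonal} if $\nu(\sum g_I^py^I)=\min\nu(g_I^py^I)$ for all $g_I$. In this case the last inequality is an equality, so
\begin{equation}\label{e-orth}
(p-1)A_\phi(\nu)=\nu(g_0),\quad\text{where } g_0=(y_1\cdots y_r)^{p-1}/\gamma,\ \ \phi(g_0)=1 .
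\end{equation}

A \emph{chart} is a regular finitely generated $\kappa$-algebra $\cA$ with fraction field $M$ such that $\phi$ restricts to a generator of $\operatorname{Hom}_{\cA}(F_*\cA,\cA)$. Any finitely generated $\kappa$-algebra with fraction field $M$ becomes a chart after inverting one element, and remains one after inverting more. Regular $F$-finite rings are strongly $F$-regular, so on a chart
\begin{equation}\label{e-split}
\text{for each } 0\ne g\in\cA \text{ there are } e\ge1,\ h\in \cA \text{ with } \phi^e(gh)=1 .
\end{equation}

\subsection{Abhyankar valuations}\label{ss-abh}
Let $w$ be a valuation of $M/\kappa$ of any rank, and write $\bar g$ for the initial form of $g$ in the graded ring $\gr_wM$. Elements of $M^*$ are \emph{independent} for $w$ if their initial forms are algebraically independent over $\kappa$. Equivalently, the value of every polynomial in them is the least value of its terms. The valuation is \emph{Abhyankar} if some transcendence basis is independent. By Abhyankar's inequality, this property passes to intermediate fields, to coarsenings and to composites. An Abhyankar valuation with value group $\Z$ is \emph{divisorial}.

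We use Cutkosky's local uniformisation theorem \cite{Cu}, valid over any ground field: an Abhyankar valuation $w$ dominates a regular local ring $\cO$, essentially of finite type over $\kappa$ and with fraction field $M$, having regular parameters $z_1,\dots,z_s$ with rationally independent values.

Let $\kappa'$ be the residue field of $\cO$, and let $z_{s+1},\dots,z_r$ lift a $p$-basis of $\kappa'$. Every non-zero element of $\cO$ is a finite sum of distinct monomials in $z_1,\dots,z_s$ with unit coefficients. So $\gr_w\cO=\kappa'[\bar z_1,\dots,\bar z_s]$, and $z=(z_1,\dots,z_r)$ is an orthogonal $p$-basis. The same holds for the monomial valuation $w_\alpha$ with weights $\alpha\in\R_{>0}^s$ on $z_1,\dots,z_s$.

\begin{lem}\label{l-perturb}
Let $\phi$ be a Cartier map of $M$.
\begin{enumerate}
\item Let $w$ be a non-trivial real Abhyankar valuation with $A_\phi(w)\le0$. On any finite subset of $M^*$, $w$ is a limit of positive multiples of divisorial valuations $u$ with $A_\phi(u)\le0$.
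\item Let $w=(w',w'')$ be an Abhyankar valuation with values in the lexicographically ordered group $\R^2$. There are real valuations $w_\tau$, for small $\tau>0$, and an element $g_0$ with $\phi(g_0)=1$ and $(p-1)A_\phi(w_\tau)=w_\tau(g_0)$, with the following properties. For each $g\in M^*$ we have $w_\tau(g)=w'(g)+\tau w''(g)$ when $\tau$ is small. Elements independent for $w$ are independent for $w_\tau$ when $\tau$ is small.
\end{enumerate}
\end{lem}
\begin{proof}
Use the notation of \ref{ss-abh}, and take $g_0$ from \eqref{e-orth} for the basis $z$.

(1) For each $g$, the function $\alpha\mapsto w_\alpha(g)$ is a rational linear form near the point $(w(z_j))_{j\le s}$. Hence so is $A_\phi(w_\alpha)$. The coordinates of this point are rationally independent, so this form is either identically zero or negative there. Take $\alpha$ rational and nearby.

(2) Let $w_\tau$ be the monomial valuation with weights $w'(z_j)+\tau w''(z_j)$. For an element of $\cO$ and small $\tau$, the monomial of least $w$-value is the only monomial of least $w_\tau$-value. So the two initial forms are the same element of $\kappa'[\bar z_1,\dots,\bar z_s]$. Both assertions follow.
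\end{proof}

\subsection{Cartier data}\label{ss-data}
A \emph{Cartier datum} $(M/\kappa,R,\phi)$ consists of a function field, a Cartier map $\phi$, and a ring $R=\bigcup_{j\in\R_{\ge0}}R_j$ with fraction field $M$, where the $R_j$ are increasing finite-dimensional $\kappa$-subspaces such that
$$
1\in R_0,\qquad R_iR_j\subset R_{i+j},\qquad \phi(R_j)\subset R_{j/p+1}.
$$
Then $\phi^e(R_j)\subset R_{j/q+2}$. Let $m(R)$ be the least integer $m\ge1$ such that $R_m$ generates the field $M$.

A chart with a finite set of generators gives a Cartier datum: let $R_j$ consist of the polynomials of degree at most $Cj$, for a large $C$. To check the last condition, write each monomial as a $p$-th power times a monomial with exponents less than $p$.

\begin{lem}\label{l-V}
Let $(M/\kappa,R,\phi)$ be a Cartier datum of $p$-rank $r$, let $m\ge1$, and let $y$ be a $p$-basis contained in $R_m$. There are $C_0$, depending only on $p,r$, and $0\ne\Delta\in R_{C_0m}$ such that $V=\Delta^{-2}R_{C_0m}$ has the following properties for every $q\ge1$:
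\begin{itemize}
\item the $q$-components of elements of $V$ lie in $V$;
\item the $q$-components of elements of $R_{qm}$ lie in $V$; in particular $R_m\subset V$.
\end{itemize}
\end{lem}
\begin{proof}
The $p$-components of $g$ satisfy $\phi(gy^J)=\sum_I g_I\phi(y^{I+J})$. The pairing $\phi(ab)$ is non-degenerate, so $\Delta=\det(\phi(y^{I+J}))$ is not zero. By Cramer's rule there is $C_1\ge1$, depending only on $p,r$, such that $\Delta\in R_{C_1m}$ and $\Delta g_I\in R_{j/p+C_1m}$ for $g\in R_j$. Since $(g/\Delta^2)_I=(g\Delta^{p-2})_I/\Delta$, the $p$-components of $\Delta^{-2}R_j$ lie in $\Delta^{-2}R_{j/p+2C_1m}$. So its $q$-components lie in $\Delta^{-2}R_{j/q+4C_1m}$. As $R_{qm}\subset\Delta^{-2}R_{qm+2C_1m}$, we can take $C_0=8C_1$.
\end{proof}

The next lemma takes the place of vanishing theorems.

\begin{lem}\label{l-generate}
Let $\phi$ be a Cartier map of $M$, and let $U,U'$ be $\kappa$-subspaces containing $1$. Suppose that $U'$ generates the field $M$ and that $M^{pq}U=M$. Then for any $c\in M^*$, the ratios of non-zero elements of $\phi^e(cU'UU)$ generate $M$ over $\kappa$.
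\end{lem}
\begin{proof}
Let $M'$ be the field they generate over $\kappa$, and put $\psi=\phi^e(c\,\cdot)$. Multiplying $c$ by a $q$-th power we can assume $\psi(U'UU)\subset M'$. If $\partial$ is a derivation of $M/M'$, then $\partial\psi(a^{pq}g)=a^p\partial\psi(g)$. So $\partial\psi$ vanishes on $M^{pq}U=M$, and $\partial=0$ because $\psi$ is surjective. Thus $M/M'$ is finite and separable.

Suppose $\tau_1\ne\tau_2$ are $M'$-embeddings of $M$ into an algebraic closure $\Omega$. Let $\cO_i=\Omega\otimes_{\tau_i,M^q}M$. This is a local ring, and $\Omega\otimes_{\mathbb F_p}U$ surjects onto it. The map $g\mapsto\tau_i(\psi(g)^q)$ extends to a non-zero $\Omega$-linear form $\psi_i$ on $\Omega\otimes_{\mathbb F_p}M$ which factors through $\cO_i$. The forms $\psi_1,\psi_2$ agree on $\Omega\otimes U'UU$.

Pick $x\in U'$ with $\tau_1(x)\neq\tau_2(x)$. Then $g=1\otimes x-\tau_2(x)\otimes1$ is a unit in $\cO_1$ but not in $\cO_2$. Pick $h\in\Omega\otimes U$ inverse to $g$ in $\cO_1$. Then $1-gh$ is zero in $\cO_1$ and a unit in $\cO_2$. So $\psi_1$ vanishes on $(1-gh)(\Omega\otimes U)$ and $\psi_2$ does not, a contradiction.
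\end{proof}

\subsection{Semivaluations}
A \emph{semivaluation} on a ring is defined like a valuation, except that non-zero elements may have value $\infty$. A \emph{degree function} on a domain $S$ is a function $\deg\colon S\to\R\cup\{-\infty\}$ with $\deg0=-\infty$, $\deg 1=0$, $\deg(gh)\le\deg g+\deg h$ and $\deg(g-h)\le\max\{\deg g,\deg h\}$. We put $\rho(g)=\lim_l\deg(g^l)/l$.

\begin{lem}\label{l-semival}
Let $\deg$ be a degree function on $S$ which is non-negative on $S\setminus\{0\}$. Suppose we are given a family of additive maps $\psi\colon S\to S$, each with its own numbers $q$ and $a$, such that $\psi(g^qg')=g\psi(g')$ and $\deg\psi(g)\le\deg(g)/q+a$. Then for any $0\ne h\in S$ there is a semivaluation $\nu$ such that
$$
\nu\ge-\deg,\qquad \nu(h)=-\rho(h),\qquad \nu(\psi(g))\ge\nu(g)/q-a\ \text{ for all }\psi,g.
$$
\end{lem}
\begin{proof}
First we show $\rho(\psi(g))\le\rho(g)/q+a$. Fix $b>\rho(g)$ and put $\mu(x)=\sup_{l\ge0}(\deg(xg^l)-lb)<\infty$. Then $\deg\le\mu$, $\mu(gx)\le\mu(x)+b$ and $\mu(x'x)\le\deg x'+\mu(x)$. Since $\psi(x)g^l=\psi(xg^{ql})$, also $\mu(\psi(x))\le\mu(x)/q+a$. Hence
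$$
\mu(x\psi(g))=\mu(\psi(x^qg))\le\mu(x)+b/q+a .
$$
Iterating gives $\deg(\psi(g)^l)\le\mu(1)+l(b/q+a)$, which proves the claim.

Consider the degree functions $\delta\le\rho$ with $\delta(g^l)=l\delta(g)$, $\delta(h)=\rho(h)$ and $\delta(\psi(g))\le\delta(g)/q+a$ for all $g,l,\psi$. The function $\rho$ is one of them, and by Zorn's lemma there is a minimal one, $\delta$. For $x$ with $\delta(x)\ne-\infty$, the decreasing limit
$$
\delta_x(g)=\lim_l\big(\delta(gx^l)-l\delta(x)\big)
$$
satisfies $\delta_x\le\delta$ and $\delta_x(gx)=\delta_x(g)+\delta(x)$. It has all the properties required of $\delta$, except possibly $\delta_x(h)=\rho(h)$; for the last property use $\psi(g)x^l=\psi(gx^{ql})$. Taking $x=h$ gives $\delta_h=\delta$ by minimality, so $\delta(gh)=\delta(g)+\delta(h)$ for all $g$. Then $\delta_x(h)=\delta(h)$ for every $x$, and so $\delta_x=\delta$. Thus $\nu=-\delta$ is a semivaluation.
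\end{proof}

\subsection{Ultraproducts}\label{ss-ultra}
Fix a non-principal ultrafilter on the natural numbers. When working with a sequence of objects we usually drop the index, and assertions are meant to hold for almost all indices. \emph{Bounded} means bounded independently of the index. A bold letter denotes an ultraproduct, so an element of $\bM$ is represented by a sequence of elements of the fields $M$.

An ideal of $\bB[T_1,\dots,T_h]$, with a finite set of generators, determines a sequence of ideals of $B[T_1,\dots,T_h]$. We use the results of van den Dries and Schmidt \cite{DS}: ideal membership, primality, minimal primes and dimension correspond under this operation.

\begin{lem}\label{l-transfer}
Let $M/B$ be a sequence of function fields of fixed $p$-rank $r$ and transcendence degree $n$, with Cartier maps $\phi$. Let $\bE\subset\bM$ be generated over $\bB$ by finitely many elements whose terms generate $M$ over $B$. Suppose $\trdeg(\bE/\bB)=n$ and $\phi$ restricts to a Cartier map of $\bE$. Then for each divisorial valuation $\mathbf u$ of $\bE/\bB$ there are divisorial valuations $u$ of $M/B$ such that $A_\phi(u)=A_\phi(\mathbf u)$ and, for each $g\in\bE$, $u(g)=\mathbf u(g)$ for almost all indices.
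\end{lem}
\begin{proof}
Choose a finitely generated $\bB$-subalgebra of $\bE$, containing the given generators or their inverses, in which $\mathbf u$ is defined by a prime element $z_1$. By \ref{ss-ultra}, a presentation of it gives a sequence of $n$-dimensional domains in which $z_1$ is prime. These map onto subrings with fraction field $M$, so they embed in $M$. Let $u$ be the order along $z_1$. Divisibility by $z_1^j$ is preserved in both directions, so the values agree.

Let $z_2,\dots,z_r$ lift a $p$-basis of the residue field of $\mathbf u$. Then $\cO_{\mathbf u}=\cO_{\mathbf u}^p[z]$. Applying this to the algebra generators and to a $p$-basis of $\bB$ gives $\cO_u=\cO_u^p[z]$. So $z$ is an orthogonal $p$-basis for $u$. An identity $\phi=\phi_z(\gamma\,\cdot)$ can be tested on finitely many monomials, so it passes from $\bE$ to $M$. Now apply \eqref{e-orth}.
\end{proof}

\section{\bf Fibrations with bounded generic fibre}

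\subsection{Setting}\label{ss-setting}
Consider a sequence of Cartier data $(M/\kappa,R,\phi)$ of fixed $p$-rank $r$ with $m=m(R)\to\infty$. Choose a $p$-basis $y$ in $R_m$, and let $C_0,\Delta,V$ be as in Lemma \ref{l-V}. Let $\bM_0\subset\bM$ be the field of ratios of elements of $R_{Cm}$ with $C$ bounded. By the lemma, $\bM_0$ is generated by $\bV$ and has $p$-basis $y$. It is stable under $\phi$. Note that $\dim_\kappa V$ need not be bounded.

\begin{prop}\label{p-fibration}
In this setting there are subfields $B\subset M$, with $M/B$ finitely generated and $\kappa$ algebraic over $B$, such that
\begin{enumerate}
\item $\dim_BBV$ is bounded;
\item $\bE=\bB(\bV)$ is a function field over $\bB$ with $p$-basis $y$, the map $\phi$ restricts to a Cartier map of $\bE$, and $\trdeg(\bE/\bB)=\trdeg(M/B)$;
\item there is $0\neq c\in\bB\bV$ such that, for each $q$, $cB\subset B^qV$ for almost all indices;
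\item $\trdeg(M/B)\ge1$.
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Step 1.}
In this step we attach closed sets to the relations over $M^q$.
Let $\Omega\supset M$ be algebraically closed of infinite transcendence degree over $\kappa$, and let $Y=\Spec\kappa[V]$. A point of $Y_\Omega$ is a $\kappa$-homomorphism $\kappa[V]\to\Omega$. If it is injective we extend it to $M$. Let $\sigma$ be the inclusion. A \emph{$q$-relation} is an identity $\sum a_j^qv_j=0$ with $a_j\in M$ and $v_j\in V$. For an injective point $\tau$ put
$$
Z_q(\tau)=\Big\{\xi\in Y_\Omega \;\Big|\; \sum\tau(a_j)^q\xi(v_j)=0\text{ for every $q$-relation}\Big\}.
$$
Then $\tau\in Z_q(\tau)\subset Z_{pq}(\tau)$. We claim that
\begin{equation}\label{e-trans}
Z_{q'}(\tau)\subset Z_{qq'}(\sigma)\quad\text{for every injective }\tau\in Z_q(\sigma).
\end{equation}
Let $\sum a_j^{qq'}v_j=0$, and let $v_{jI}\in V$ be the $q'$-components of $v_j$. Then $\sum_ja_j^qv_{jI}=0$, so $\sum_ja_j^q\tau(v_{jI})=0$, for every $I$. Hence the vector $(a_j^q)$ is an $\Omega$-linear combination of vectors $(\tau(b_j))$ with $b_j\in M$ and $\sum_jb_jv_{jI}=0$ for all $I$. Each of these gives a $q'$-relation $\sum b_j^{q'}v_j=0$. Therefore $\sum a_j^{qq'}\xi(v_j)=0$ for $\xi\in Z_{q'}(\tau)$, as claimed.\\

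\emph{Step 2.}
In this step we find the fibration.
For each $q$, the dimension of $Z_q(\sigma)$ at $\sigma$ is constant for almost all indices. This constant is non-decreasing in $q$ and at most $r$, so it equals some $n'$ for all $q\ge q_0$. Let $G$ be an $n'$-dimensional component of $Z_{q_0}(\sigma)$ through $\sigma$. Let $\tau$ be a generic point of $G$ over the algebraic closure $\overline M$. It is injective since it specialises to $\sigma$.

Let $G'$ be any $n'$-dimensional component of $Z_{q_0}(\tau)$ through $\tau$, and let $H$ be the smallest closed set defined over $\overline M$ containing $G'$. Then $H$ is irreducible and contains $\tau$, hence $G$ and $\sigma$. By \eqref{e-trans}, $H\subset Z_{q_0^2}(\sigma)$. So $\dim H\le n'$ and $G'=H=G$.

Choose a $\kappa$-automorphism $\alpha$ of $\Omega$ with $\alpha\sigma=\tau$. It carries $Z_{q_0}(\sigma)$ to $Z_{q_0}(\tau)$. Hence $G$ is the only $n'$-dimensional component of $Z_{q_0}(\sigma)$ through $\sigma$, and $\alpha(G)=G$. Let $B_1\supset\kappa$ be the field of definition of $G$. It is fixed pointwise by $\alpha$, so $\sigma$, like $\tau$, is a generic point of $G$ over $B_1$. Thus $M_1=B_1(V)$ is the function field of $G$ over $B_1$. It is separable over $B_1$ of transcendence degree $n'$.\\

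\emph{Step 3.}
In this step we show that $G$ is bounded.
Inside $\Spec\operatorname{Sym}_\kappa V$ consider the subscheme $Y'\supset Y$ given by
\begin{equation}\label{e-eqs}
[1]=1,\qquad [v]=\sum_I[v_I]^p[y]^I\quad(v\in V),
\end{equation}
where $[v]$ is the coordinate given by $v$, and the $v_I$ are the $p$-components. Since $\kappa\subset V$, the absolute differentials of $Y'$ are generated by the $r$ elements $d[y_j]$. Let $(\cO,\mathfrak m)$ be the local ring of $Y'$ at the generic point of $Y$. The sequence
$$
0\to\mathfrak m/\mathfrak m^2\to\Omega^1_{\cO/\mathbb F_p}\otimes M\to\Omega^1_{M/\mathbb F_p}\to0
$$
is exact and its last term has dimension $r$. So $\mathfrak m=0$, and $Y'_\Omega=Y_\Omega$ near $\sigma$.

Choose $x_1,\dots,x_h\in V$ forming a basis of $M^{q_0}V$ over $M^{q_0}$. Then $h\le q_0^r$. Write $v=\sum_la_l(v)^{q_0}x_l$ for $v\in V$. Taking $q_0$-components and using Cramer's rule gives
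\begin{equation}\label{e-cramer}
a_l(v)=\sum_Ic_{lI}v_I,\qquad\text{with } c_{lI}\in\bM_0\text{ independent of }v .
\end{equation}
The $q_0$-relations cut out a linear space on which $[v]=\sum a_l(v)^{q_0}[x_l]$. The coordinates $[x_l]$ embed this space in $\mathbb A^h$. Let $Z'\subset\mathbb A^h$ be its intersection with $Y'_\Omega$, which agrees with $Z_{q_0}(\sigma)$ near $\sigma$. The equations of $Z'$ are \eqref{e-eqs} and the $\kappa$-linearity of $v\mapsto[v]$. They have bounded degree, so boundedly many suffice, and by \eqref{e-cramer} their coefficients lie in $\bM_0$.

By \ref{ss-ultra}, the ideal of $G$ in $\mathbb A^h$ is generated in bounded degree. The ultraproduct of $G$ is the only $n'$-dimensional component of the ultraproduct of $Z'$ through the $\bM_0$-rational point $\sigma$. So it is defined over $\bM_0^{1/q_1}$ for some $q_1$. Taking generators of the ideal in reduced echelon form, we get finitely many equations for $G$ with coefficients in $\bB_1\cap\bM_0^{1/q_1}$.\\

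\emph{Step 4.}
In this step we prove (1) and (2).
The $x_l$ span the linear functions on $G$, so we can assume $x_1,\dots,x_{h'}$ is a basis of $B_1V$ over $B_1$. Write
$$
v=\sum_{l\le h'}b_l(v)x_l,\qquad b_l(v)\in B_1 .
$$
By Step 3 the finitely many elements $b_l(x_{l'})$ lie in $\bM_0^{1/q_1}$. Comparing linear functions on $G$ gives $b_l(v)=\sum_{l'}a_{l'}(v)^{q_0}b_l(x_{l'})$.

Let $W\subset B_1$ be the $\kappa$-span of $1$, of all $b_l(v)$, and of the coefficients of the equations just chosen. Then $G$ is defined over $\kappa(W)$, so $B_1=\kappa(W)$. By \eqref{e-cramer} there are a bounded $C_2$ and $0\ne s\in R_{C_2m}$ such that
\begin{equation}\label{e-W}
s\,w^{q_1}\in R_{C_2m}\quad\text{for all }w\in W .
\end{equation}
Put $B=B_1^{q_1}\subset M$. The degree $[B_1:B]$ is bounded, which gives (1). So $\bE$ is finitely generated over $\bB$, and it contains $\bM_0$. By \eqref{e-W}, $\bB$ has a $p$-basis inside $\bM_0$. Hence $\bE=\bE^p(y)$, so $y$ is a $p$-basis of $\bE$ and $\phi(\bE)=\bE$. Comparing $p$-ranks gives $\trdeg(\bE/\bB)=\trdeg(M/B)=n'$.\\

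\emph{Step 5.}
In this step we show that on the base the relations cut out an isolated point.
Define $Z_q^W\subset(\Spec\kappa[W])_\Omega$ in the same way as $Z_q(\sigma)$, with $B_1,W$ in place of $M,V$. Fix $q\ge q_0$ larger than $\deg G$. Then $x_1,\dots,x_{h'}$ are linearly independent over the field $B_1M_1^q$. Indeed, a dependence would give a non-zero linear function on $G$ vanishing to order at least $q$ at the smooth point $\sigma$, contrary to B\'ezout's theorem.

So a $q$-relation $\sum a_j^qv_j=0$ gives $\sum_ja_j^qb_l(v_j)=0$ for each $l$. As $M_1/B_1$ is separable, $M_1^q$ and $B_1$ are linearly disjoint over $B_1^q$. Hence each of these identities is an $M_1^q$-linear combination of $q$-relations of $W$ with coefficients in $B_1^q$.

Put $Y_1=\Spec\kappa[V,W]$. We have shown that the inverse image of $Z_q^W$ in $(Y_1)_\Omega$ maps into $Z_q(\sigma)$. Near its generic point, $Y_1$ is flat of relative dimension $n'$ over $\Spec\kappa[W]$ and quasi-finite over $Y$. Since $Z_q(\sigma)$ has dimension $n'$ at $\sigma$, the set $Z_q^W$ has dimension zero at the point given by the inclusion $\kappa[W]\subset\Omega$.\\

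\emph{Step 6.}
In this step we prove (3).
Fix $q$, and choose $q'\ge(r+1)C_2q$ large enough for Step 5. For the moment fix an index. Let $\cO$ be the localisation of $B_1\otimes_\kappa\kappa[W]$ at the kernel of multiplication. Its dimension $b$ is at most $r$. By Step 5, the elements $\sum a_j^{q'}\otimes w_j$ given by the $q'$-relations of $W$ generate an ideal of finite colength. So some $B_1$-linear combinations $t_1,\dots,t_b$ of them form a system of parameters.

The ring $\cO/(t_1,\dots,t_b)$ is spanned over $B_1$ by $1\otimes W^{(j_0)}$ for some $j_0$. Hence for $Q\gg0$ the ring $\cO/(t_1^{Q/q'},\dots,t_b^{Q/q'})$ is spanned by $1\otimes W^{(j)}$, where $j=(r+1)Q/q'$. This ring surjects onto $B_1\otimes_{\kappa B_1^Q}B_1$. Therefore $B_1=B_1^QW^{(j)}$. Raising to the power $q_1$ and using \eqref{e-W} we get
$$
s^jB\subset B^QR_{mQ/q},\qquad s^j\in R_{mQ/q}.
$$
Let $c'\in V$ be a non-zero $(Q/q)$-component of $s^j$. For $a\in B$, the corresponding component of $s^ja^{Q/q}$ is $c'a$. By the last inclusion and Lemma \ref{l-V}, it lies in $B^qV$.

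Thus the $B$-subspace $\{c'\in BV\mid c'B\subset B^qV\}$ is non-zero. As $q$ grows, the ultraproducts of these subspaces form a decreasing chain of non-zero subspaces of the finite-dimensional space $\bB\bV$. Take $c\ne0$ in their intersection.\\

\emph{Step 7.}
In this step we prove (4).
If $n'=0$, then $G=\{\sigma\}$, $B_1=M$ and $B=M^{q_1}$. By (3) there is a constant $C$ such that for each $q$ we have $M=M^{pq}R_{Cm}$ for almost all indices. By Lemma \ref{l-generate} with $U=R_{Cm}$ and $U'=R_m$, the space $R_{(2C+1)m/q+2}$ generates $M$. For large $q$ this contradicts $m=m(R)\to\infty$.
\end{proof}

\section{\bf Approximation by Abhyankar valuations}

In this section $\phi$ is a Cartier map of a function field $M/\kappa$, and $\nu$ is a valuation with $A_\phi(\nu)<\infty$.

\begin{lem}\label{l-almost}
For each $\delta>0$ there is a $p$-basis $y$ such that $\nu(g_I^qy^I)\ge\nu(g)-q\delta$ for every $g\in M$, every $q$, and every $q$-component $g_I$.
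\end{lem}
\begin{proof}
Take any $p$-basis $x$, and put $L_j=M^p(x_1,\dots,x_j)$. For each $j$ there is $c\in M^*$ such that $\phi(c\,\cdot)$ vanishes on $L_{j-1}$ and sends $x_j$ to $1$. Since $A_\phi(\nu)<\infty$, the number $\delta_j=\sup_{h\in L_{j-1}}\nu(x_j-h)$ is finite. Choose $y_j\in x_j+L_{j-1}$ with $\nu(y_j)\ge\delta_j-\delta'$, where $\delta'>0$ is small.

Let $0\ne P=\sum_{i<p}c_iT^i\in L_{j-1}[T]$, and let $\beta$ be a root in an algebraic closure of the completion $\widehat L$ of $L_{j-1}$. As $y_j$ is purely inseparable over $\widehat L$, all conjugates of $\beta$ are at the same distance from $y_j$. Since $\beta$ has degree less than $p$, their average is defined and lies in $\widehat L$. So $\nu(y_j-\beta)\le\delta_j$, which implies
$$
\nu(y_j-\beta)\le\min\{\nu(y_j),\nu(\beta)\}+\delta' .
$$
Summing over the roots, Gauss's lemma gives $\nu(P(y_j))\le\min_i\nu(c_iy_j^i)+p\delta'$. Going down the tower, we get $\nu(g_I^py^I)\ge\nu(g)-rp\delta'$ for the $p$-components. Take $rp\delta'\le\delta$ and iterate; the total loss for the $q$-components is at most $(1+p+\dots+q/p)\delta\le q\delta$.
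\end{proof}

The next lemma is standard in tropical geometry.

\begin{lem}\label{l-trop}
Let $v_1,\dots,v_h\in M^*$ generate $M$ over $\kappa$, and suppose $v_1,\dots,v_s$ are independent for $\nu$. There is a valuation $w$ with $w(v_l)=\nu(v_l)$ for all $l$, for which $v_1,\dots,v_s$ can be completed to an independent transcendence basis taken from the $v_l$.
\end{lem}
\begin{proof}
Let $\kappa'$ and $M'$ be the fraction fields of the group algebras $\kappa[t^\R]$ and $M[t^\R]$. Extend $\nu$ by $\nu(\sum g_at^a)=\min(\nu(g_a)+a)$. Let $\cO$ be the valuation ring of $\kappa'$, and put $v_l'=t^{-\nu(v_l)}v_l$. The domain $\cO[v_1'^{\pm1},\dots,v_h'^{\pm1}]$ is of finite type over a valuation ring. So its special fibre is equidimensional of dimension $\trdeg(M/\kappa)$ \cite[14.3.10]{EGA}.

Take a component of the special fibre through the centre of $\nu$. On it $v_1',\dots,v_s'$ are algebraically independent, and we complete them to a transcendence basis of its function field using other $v_l'$. Take a valuation of $M'$ dominating the generic point of this component. It restricts to the Gauss valuation on the field generated over $\kappa'$ by this basis. As $M'$ is finite over that field, the valuation is real. Let $w$ be its restriction to $M$.
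\end{proof}

\begin{prop}\label{p-approx}
Let $f_1,\dots,f_s$ be independent for $\nu$, let $\Sigma\subset M^*$ be a finite set containing them, and let $a>A_\phi(\nu)$. There is an Abhyankar valuation $w'$ which agrees with $\nu$ on $\Sigma$, for which the $f_j$ are independent, and with $A_\phi(w')\le a$.
\end{prop}
\begin{proof}
Take $y$ from Lemma \ref{l-almost}, and write $\phi=\phi_y(\gamma\,\cdot)$. Add $\gamma$ and the $y_j$ to $\Sigma$, and close $\Sigma$ under inversion. Applying Lemma \ref{l-V} to a chart with $m$ large, we get a finite-dimensional space $V\supset\kappa\cup\Sigma$ which generates $M$ and is closed under taking components. Choose a basis of $V$ compatible with the filtration defined by $\nu$. Apply Lemma \ref{l-trop} to the $f_j$ together with this basis. We get a valuation $w$ with $w\ge\nu$ on $V$, and a $w$-independent transcendence basis $\Theta\subset V$ which contains the $f_j$ and on which $w=\nu$. Also $w=\nu$ on $\Sigma$, since $\Sigma=\Sigma^{-1}$.

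Let $\partial_\alpha$ be the Hasse derivatives with respect to $y$. They are given by
$$
y^\alpha\partial_\alpha g=\sum_I\binom I\alpha g_I^qy^I\qquad\text{for any } q>\max\alpha_j .
$$
If $\alpha\ne0$ we can take $q\le p|\alpha|$. For $g\in V$ we have $w(g_I)\ge\nu(g_I)$, hence
\begin{equation}\label{e-taylor}
w(y^\alpha\partial_\alpha g)\ge\nu(g)-p\delta|\alpha| .
\end{equation}
So the homomorphism $g\mapsto\sum(y^\alpha\partial_\alpha g)T^\alpha$ maps $\kappa[V]$ to the ring of series $\sum c_\alpha T^\alpha$ with $w(c_\alpha)+2p\delta|\alpha|\to\infty$. Pulling back the Gauss valuation of that ring gives a valuation
$$
w'(g)=\min_\alpha\{w(y^\alpha\partial_\alpha g)+2p\delta|\alpha|\},\qquad g\in\kappa[V].
$$
We have $w'\le w$ on $\kappa[V]$, and $w'\ge\nu$ on $V$ by \eqref{e-taylor}. Hence $w'$ is trivial on $\kappa$, agrees with $\nu$ on $\Sigma$, and agrees with $w$ on $\kappa[\Theta]$. In particular $\Theta$ is independent for $w'$.

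The $\partial_\beta$ preserve $\kappa[V]$, and $\partial_\alpha\partial_\beta$ is an integer multiple of $\partial_{\alpha+\beta}$. So
$$
w'(\partial_\beta g)\ge w'(g)-\nu(y^\beta)-2p\delta|\beta| .
$$
For $\beta=(p-1,\dots,p-1)$ we have $\partial_\beta g=\phi_y(g)^p$. For this $\beta$ the inequality extends from $\kappa[V]$ to $M$, by multiplying with $p$-th powers. Thus $A_{\phi_y}(w')\le\sum\nu(y_j)+2pr\delta$. By \eqref{e-twist}, $A_\phi(w')\le A_\phi(\nu)+2pr\delta$. Take $\delta$ small.
\end{proof}

\section{\bf Valuations of non-positive weight}

\subsection{Main results}
The first theorem removes the error term in Proposition \ref{p-approx}. The second is the one we apply to varieties.

\begin{thm}\label{t-abh}
Let $\phi$ be a Cartier map of a function field $M/\kappa$. Suppose that
\begin{itemize}
\item $\nu$ is a valuation with $A_\phi(\nu)<\infty$,
\item $f_1,\dots,f_s$ are independent for $\nu$, and $\trdeg(M/\kappa)\le s+n$,
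\item $\Sigma\subset M^*$ is a finite set containing the $f_j$.
\end{itemize}
Then there is an Abhyankar valuation $w$ which agrees with $\nu$ on $\Sigma$, for which the $f_j$ are independent, and with $A_\phi(w)\le A_\phi(\nu)$.
\end{thm}

\begin{thm}\label{t-thin}
Given $p,r,n$ and $\eta>0$, there is a natural number $m_0$ with the following property. Suppose that
\begin{itemize}
\item $(M/\kappa,R,\phi)$ is a Cartier datum of $p$-rank $r$ with $m(R)>m_0$,
\item $\trdeg(M/\kappa(R_1))\le n$, and
\item $P_1,P_2,\ldots\in R$ is an ordered transcendence basis of $M/\kappa$.
\end{itemize}
Then there is a divisorial valuation $u$ such that
\begin{enumerate}
\item $A_\phi(u)\le0$;
\item $|u(g)|\le\eta j$ for all $j$ and all $0\neq g\in R_j$;
\item for some $l$, $u$ is trivial on $\kappa(P_1,\dots,P_{l-1})$ and $u(P_l)<0$.
\end{enumerate}
\end{thm}

We use induction on $n$, which we indicate by a subscript. Theorem \ref{t-abh}$_0$ holds with $w=\nu$. So the next two propositions prove both theorems for all $n$.

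\begin{prop}
Theorem \ref{t-abh}$_{n-1}$ implies Theorem \ref{t-thin}$_n$.
\end{prop}
\begin{proof}
\emph{Step 1.}
In this step we pass to the bounded fibre.
Suppose there is a sequence of counterexamples with $m=m(R)\to\infty$. We use the notation of \ref{ss-setting} and Proposition \ref{p-fibration}. If $g\in R_1$, then $1,g,\dots,g^m\in V$, so $g$ is algebraic over $B$ because $\dim_BBV$ is bounded. Hence $1\le\trdeg(\bE/\bB)\le n$. Let $P=P_l$ be the first element of the given basis which is transcendental over $B$. It suffices to find divisorial valuations $u$ of $M/B$ satisfying (1), (2) and $u(P)<0$.

Write $\phi=\phi_y(\gamma\,\cdot)$ with $\gamma\in\bE$. Put $\Sigma=\{y_1,\dots,y_r,\gamma,\Delta\}$ and $\theta(u)=\max_{g\in\Sigma}|u(g)|$. For any valuation $u$, the $q$-components of $g\in M$ satisfy
\begin{equation}\label{e-low}
u(g)/q\ge\min_Iu(g_I)-r\theta(u).
\end{equation}
If $A_\phi(u)\le0$, then $A_{\phi_y}(u)\le\theta(u)$. Since $g_I=\phi_y^e(gy^J)$ with $J=(q-1,\dots,q-1)-I$, \eqref{e-weight} then gives
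\begin{equation}\label{e-up}
u(g_I)\ge u(g)/q-(r+1)\theta(u).
\end{equation}

Suppose the valuations $u$ come from a divisorial valuation of $\bE/\bB$ by Lemma \ref{l-transfer}. A valuation of $\bE/\bB$ takes finitely many values on the finite-dimensional space $\bB\bV$, so $|u|$ is bounded on $V\setminus\{0\}$. For $j\ge m$ choose $q$ with $j\le qm\le pj$; for $j<m$ pass to a power of $g$. Then Lemma \ref{l-V} and \eqref{e-low} give a constant $C>0$ with
\begin{equation}\label{e-size}
u(g)\ge-Cj/m\quad\text{for all } g\in BR_j .
\end{equation}
If $A_\phi(u)\le0$, then \eqref{e-up} gives in the same way $u(g)\le Cj/m$ for $0\ne g\in R_j$. So (2) is automatic for such $u$.\\

\emph{Step 2.}
In this step we choose a chart.
Multiplying the element $c$ of Proposition \ref{p-fibration} by $\Delta^2$, we have $c\in BR_{C_0m}$ and $cB\subset B^qR_{C_0m}$. Hence, for each $e$ and almost all indices,
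\begin{equation}\label{e-adj}
\phi^e(c\,BR_j)\subset BR_{(j+C_0m)/q+2}\quad\text{for all }j .
\end{equation}
On the ring $S=BR$ put $\deg g=\inf\{j\mid g\in BR_j\}$ for $g\neq0$. The finitely generated algebra $\bB[\mathbf R_{C_0m}]$ has fraction field $\bE$. Choose $t\ne0$ in it such that $\cA=\bB[\mathbf R_{C_0m}][1/t]$ is a chart in which $c$ and the elements of $\Sigma$ are units.

Consider semivaluations of $\cA$, trivial on $\bB$, which are $\ge-C_0$ on $\mathbf R_{C_0m}$ and $\ge-1$ at $1/t$. On each element of $\cA$ they are uniformly bounded below. So there is $\theta_0$ such that $\theta\le\theta_0$ for all of them. Fix an integer $\beta>(r+3)\theta_0$.\\

\emph{Step 3.}
In this step we replace $P$, which need not lie in $\bE$, by an element $f\in\cA$. We claim that $f$ can be chosen so that, for almost all indices, it is a component of a power of $P$ and
\begin{equation}\label{e-peak}
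\rho(\Delta^2ft^\beta)\ge\beta(m+\deg t).
\end{equation}
Here $\Delta^2f\in R$ by the proof of Lemma \ref{l-V}, so the left side makes sense.

Take a normal projective compactification of $\Spec\cA$. For an integer $\pi$, let $\mathbf U\subset\cA$ be the space of elements with poles of order at most $\pi$ along each boundary divisor. It is the ultraproduct of finite-dimensional $B$-subspaces $U\subset M$, and $V\subset U$ if $\pi$ is large. Some power of $P$ is not in $U$, while its $q$-components lie in $V$ for $q\gg0$. So it has a component $f\notin U$ whose $p$-components all lie in $U$. Then $f\in\cA\setminus\mathbf U$, so $f$ has a pole of order greater than $\pi$ along some boundary divisor $F$.

By \eqref{e-size} for $\ord_F$, applied to powers of $\Delta^2ft^\beta$,
$$
\rho(\Delta^2ft^\beta)\ge\frac mC\big(\pi-\ord_F(\Delta^2t^\beta)\big).
$$
There are finitely many $F$, and $\deg(t)/m$ is bounded. So \eqref{e-peak} holds when $\pi$ is large.\\

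\emph{Step 4.}
In this step we find a real valuation of $\bE$.
At each index apply Lemma \ref{l-semival} to $S$, to $h=\Delta^2ft^\beta$, and to those maps $\phi^e(c\,\cdot)$ for which \eqref{e-adj} holds at that index. We get a semivaluation $\nu'$, trivial on $B$. It is finite at $t$, so it extends to $S[1/t]$. Put $\lambda=m+\deg t+\nu'(t)$. Then $\lambda\ge m$ and $\lambda\ge\nu'(t)$, and \eqref{e-peak} gives $\nu'(\Delta^2f)\le-\beta\lambda$.

Let $\nu$ be the limit of $\nu'/\lambda$ along the ultrafilter. It is a semivaluation of $\cA$ of the kind considered in Step 2. Hence
\begin{equation}\label{e-neg}
\nu(f)\le-\beta+2\theta_0<-(r+1)\theta(\nu).
\end{equation}
The last inequality in Lemma \ref{l-semival} extends to $S[1/t]$ by multiplying with powers of $t^q$. Since $\lambda\ge m\to\infty$, in the limit it gives
$$
\nu(\phi^e(cg))\ge(\nu(g)-C_0)/q\qquad\text{for all } g\in\cA,\ e\ge1 .
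$$
By \eqref{e-split}, $\nu$ is finite on $\cA\setminus\{0\}$. So it is a valuation of $\bE$, and the inequality holds for all $g\in\bE$. By \eqref{e-weight}, $A_\phi(\nu)\le(C_0+\nu(c))/(q-1)$ for every $q>1$. Thus $A_\phi(\nu)\le0$.\\

\emph{Step 5.}
In this step we make the valuation divisorial.
Since $\nu(f)\ne0$, the single element $f$ is independent for $\nu$. Theorem \ref{t-abh}$_{n-1}$ gives an Abhyankar valuation of $\bE/\bB$ of non-positive weight which agrees with $\nu$ on $\Sigma\cup\{f\}$. By Lemma \ref{l-perturb}(1) and \eqref{e-neg}, there is a divisorial valuation $\mathbf u$ with $A_\phi(\mathbf u)\le0$ and $\mathbf u(f)<-(r+1)\theta(\mathbf u)$.

Lemma \ref{l-transfer} gives divisorial valuations $u$ of $M/B$ with the same two properties. As $f$ is a component of a power of $P$, \eqref{e-up} forces $u(P)<0$. By Step 1 this contradicts the choice of the sequence.
\end{proof}

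\begin{prop}
Theorems \ref{t-abh}$_{n-1}$ and \ref{t-thin}$_n$ imply Theorem \ref{t-abh}$_n$.
\end{prop}
\begin{proof}
\emph{Step 1.}
In this step we introduce compact sets of valuations.
We can assume $\trdeg(M/\kappa)=s+n$. Enlarging $\Sigma$, we can assume it generates a chart $\cA$. Let $R$ be the Cartier datum attached to it in \ref{ss-data}, with $\Sigma\subset R_1$. Write $f=(f_1,\dots,f_s)$.

For $a\in\R$, let $\cZ_a$ be the set of valuations $w$ which agree with $\nu$ on $\Sigma$, for which $f$ is independent, and with $A_\phi(w)\le a$. These conditions are closed under pointwise convergence. For $0\ne g\in\cA$, the value $w(g)$ is bounded below on $\cZ_a$. It is then bounded above by \eqref{e-split} and \eqref{e-weight}. So $\cZ_a$ is compact.\\

\emph{Step 2.}
In this step we choose an extremal point of $\cZ_a$, for $a>A_\phi(\nu)$.
Put $\cZ^0=\cZ_a$. It contains an Abhyankar valuation by Proposition \ref{p-approx}. Suppose we have $P_1,\dots,P_{l-1}\in\cA$ and a compact set $\cZ^{l-1}$, containing an Abhyankar valuation, for all of whose members $f,P_1,\dots,P_{l-1}$ are independent. If $l\le n$, choose $P_l\in\cA$ such that $f,P_1,\dots,P_l$ are independent for that Abhyankar valuation.

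The members of $\cZ^{l-1}$ for which $f,P_1,\dots,P_l$ are independent form a non-empty compact set. Let $\cZ^l$ be its subset on which the value of $P_l$ is minimal. Applying Theorem \ref{t-abh}$_{n-1}$ to any member of $\cZ^l$, with the set $\Sigma\cup\{P_1,\dots,P_l\}$, shows that $\cZ^l$ contains an Abhyankar valuation. In the end we get an Abhyankar valuation $w_a\in\cZ^n$.\\

\emph{Step 3.}
Let $m_0$ be given by Theorem \ref{t-thin}$_n$ for $\eta=1/2$ and the $p$-rank of $M$. In this step we show that $R_{m_0}$ contains a transcendence basis independent for $w=w_a$.

Let $\widetilde M$ be the fraction field of $\gr_wM$, and let $\widetilde R_j$ be the span of the initial forms of elements of $R_j$. Take the orthogonal $p$-basis $z$ of \ref{ss-abh}. Then $\widetilde M/\kappa$ is a function field with $p$-basis $\bar z$. Write $\phi=\phi_z(\gamma\,\cdot)$ and put $\tilde\phi=\phi_{\bar z}(\bar\gamma\,\cdot)$. By orthogonality,
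\begin{equation}\label{e-gr}
\tilde\phi(\bar g)=
\begin{cases}
\overline{\phi(g)}&\text{if } w(g)-p\,w(\phi(g))=(p-1)A_\phi(w),\\
0&\text{otherwise.}
\end{cases}
\end{equation}
So $(\widetilde M/\kappa,\widetilde R,\tilde\phi)$ is a Cartier datum. It is enough to show $m(\widetilde R)\le m_0$.

Suppose not. Since $\bar f_j\in\widetilde R_1$, we can apply Theorem \ref{t-thin}$_n$ with the basis $\bar f,\bar P_1,\dots,\bar P_n$. We get a divisorial valuation $u$ of $\widetilde M$ with $A_{\tilde\phi}(u)\le0$. As $u$ is integer valued, it vanishes on $\widetilde R_1\setminus\{0\}$, in particular on the initial forms of elements of $\Sigma$. So for some $l$ it is trivial on $\kappa(\bar f,\bar P_1,\dots,\bar P_{l-1})$, and $u(\bar P_l)<0$.

Put $w^*(g)=(w(g),u(\bar g))\in\R^2$, ordered lexicographically. This is a valuation of $M$, equivalent to the composite of $w$ with the restriction of $u$ to the residue field of $w$. So it is Abhyankar. The elements $f,P_1,\dots,P_l$ are independent for $w^*$. Let $w_\tau$ and $g_0$ be given by Lemma \ref{l-perturb}(2).

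Since $\phi(g_0)=1$, we have $w(g_0)\le(p-1)A_\phi(w)$. If equality holds, then $\tilde\phi(\bar g_0)=1$ by \eqref{e-gr}, so $u(\bar g_0)\le0$. In either case $A_\phi(w_\tau)\le A_\phi(w)$ for small $\tau$. Moreover, for small $\tau$ the valuation $w_\tau$ agrees with $w$ on $\Sigma\cup\{P_1,\dots,P_{l-1}\}$, and $f,P_1,\dots,P_l$ are independent for it. Thus $w_\tau\in\cZ^{l-1}$. But $w_\tau(P_l)<w(P_l)$, contrary to $w\in\cZ^l$.\\

\emph{Step 4.}
In this step we let $a$ tend to $A_\phi(\nu)$.
Take a decreasing sequence of such $a$, and let $w$ be the limit of the $w_a$ along the ultrafilter. It lies in $\cZ_{A_\phi(\nu)}$, so it remains to show that it is Abhyankar.

The $w_a$ define a valuation $\mathbf w$ of the ultrapower of $M$, with values in the ultrapower of $\R$. It is trivial on the ultrapower $\boldsymbol\kappa$. The number $m_0$ does not depend on $a$, and $R_{m_0}$ is finite-dimensional. So by Step 3 there are $s+n$ elements of $\boldsymbol\kappa R_{m_0}$ which are independent for $\mathbf w$ over $\boldsymbol\kappa$. They lie in the compositum $M'$ of $M$ and a finitely generated extension $\kappa'\subset\boldsymbol\kappa$ of $\kappa$. Together with a transcendence basis of $\kappa'/\kappa$, they form an independent transcendence basis of $M'/\kappa$. Thus $\mathbf w|_{M'}$ is Abhyankar, and so is $\mathbf w|_M$. Finally, $w$ is a coarsening of $\mathbf w|_M$.
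\end{proof}

\section{\bf Birational boundedness on $\epsilon$-lc varieties}

\begin{proof}[Proof of Theorem \ref{t-general}]
In both cases of the theorem $K_X+N$ is pseudo-effective. Put $H=K_X+2N$. Then $H$ is big, and $2H\pm N$ and $2H\pm K_X$ are pseudo-effective.\\

\emph{Step 1.}
In this step we attach a Cartier datum to $X$ and $N$.
Let $F=k(X)$; we view spaces of sections as subspaces of $F$. Let $\omega$ be a rational top form with divisor $K_X$. The Cartier operator sends $g\omega$ to $\phi_0(g)\omega$, which defines a Cartier map $\phi_0$ of $F$. Let $z$ be local coordinates at the generic point of a prime divisor $E$ over $X$, with $E=\{z_1=0\}$. If $\omega=h\,dz_1\wedge\dots\wedge dz_d$, then $\phi_0=\phi_z(h^{1-p}\,\cdot)$. So \eqref{e-orth} gives
\begin{equation}\label{e-disc}
A_{\phi_0}(\ord_E)=1+\ord_E(\omega)=a(E,X)+\ord_E(K_X),
\end{equation}
where $\ord_E(K_X)$ is the coefficient of $E$ in the pullback of $K_X$. Applying \eqref{e-weight} at the prime divisors of $X$ gives the familiar inclusion
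\begin{equation}\label{e-trace}
\phi_0^e(H^0(K_X+qD))\subset H^0(K_X+D)
\end{equation}
for every integral divisor $D$.

Let $s,t$ be variables, and put
$$
M=F(s,t),\qquad R_j=\bigoplus_{|a|+|b|\le j}H^0(aN+bK_X)\,s^at^b .
$$
Since $N$ is big, $R$ has fraction field $M$. Define a Cartier map by $\phi(gs^{pa}t^{pb+1})=\phi_0(g)s^at^{b+1}$ for $g\in F$, and by zero on the other monomials. By \eqref{e-trace}, $(M/k,R,\phi)$ is a Cartier datum of $p$-rank $d+2$.\\

\emph{Step 2.}
Let $m_0$ be given by Theorem \ref{t-thin} for $r=n=d+2$ and $\eta=\min\{\epsilon,1\}/4$. In this step we show $m(R)\le m_0$.
Suppose not, and let $u$ be the valuation given by that theorem.

Assume first that $u$ is trivial on $F$. Sections of multiples of $N$ and of $H$ give $|u(s)|\le\eta$ and $|2u(s)+u(t)|\le3\eta$. So $u(s)=u(t)=0$, and $u\ge0$ on $F[s^{\pm1},t^{\pm1}]$. As $u$ is non-trivial, it is positive on some $g\neq0$ in this ring. For large $e$ there is a monomial $h$ with coefficient in $F$ such that $\phi^e(gh)=1$. This contradicts $A_\phi(u)\le0$.

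Hence $u|_F=\ell\ord_E$ for a prime divisor $E$ over $X$ and an integer $\ell\ge1$. Put
$$
\lambda_N=u(s)-\ell\ord_E(N),\qquad\lambda_K=u(t)-\ell\ord_E(K_X).
$$
If $\phi_0(g)=1$, then $\phi(gt)=t$, so $u(g)\le(p-1)u(t)$ by \eqref{e-weight}. Thus $A_{\phi_0}(u|_F)\le u(t)$, and by \eqref{e-disc}
\begin{equation}\label{e-eps}
\epsilon\le\ell\,a(E,X)\le\lambda_K .
\end{equation}
For $G=\Div(g)+aN+bK_X\ge0$, the bound on $u(gs^at^b)$ reads
\begin{equation}\label{e-width}
|\ell\ord_E(G)+a\lambda_N+b\lambda_K|\le\eta(|a|+|b|).
\end{equation}
So $a\lambda_N+b\lambda_K\le\eta(|a|+|b|)$ whenever $aN+bK_X$ is big, hence whenever it is pseudo-effective.

If $K_X$ is pseudo-effective, we get $\lambda_K\le\eta$. In the other case we get $\lambda_N+\lambda_K\le2\eta$. There $N$ is nef and big, so there are $G\in|aN|$ with $\ord_E(G)/a$ arbitrarily small. Then \eqref{e-width} gives $\lambda_N\ge-\eta$, and so $\lambda_K\le3\eta$. Both cases contradict \eqref{e-eps}.\\

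\emph{Step 3.}
In this step we find a $p$-basis of $F$ of bounded degree.
By Step 2, the homogeneous elements of $R_{m_0}$ generate $M$. So $F$ is generated by the Laurent monomials of bidegree zero in these elements. Fix one non-zero element in each bidegree occurring in $R_{m_0}$. It is enough to use ratios of elements of equal bidegree, together with the monomials in the fixed elements given by a basis of the lattice of relations among their bidegrees.

There are only finitely many possible sets of bidegrees. Hence there is $m_1$, depending only on $m_0$, such that $F$ has a $p$-basis $x_i=g_i/h_i$, $1\le i\le d$, with
$$
g_i,h_i\in H^0(D_i),\qquad D_i=a_iN+b_iK_X,\qquad|a_i|+|b_i|\le m_1 .
$$
In particular each $2m_1H-D_i$ is pseudo-effective.\\

\emph{Step 4.}
In this step we show that $m=4pdm_1+1$ works.
Let $D-mH$ be pseudo-effective. Then $D'=D-2p\sum D_i$ is big. Fix a finite-dimensional space $U'\ni1$ generating $F$. For $q\gg0$ there is $c'\in F^*$ with $c'U'\subset H^0(K_X+qD')$. Let $U$ be the span of the monomials in the $x_i$ with exponents less than $pq$, so that $F^{pq}U=F$. With $c=c'(h_1\cdots h_d)^{2pq}$ we have
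$$
cU'UU\subset H^0(K_X+qD).
$$
By \eqref{e-trace} and Lemma \ref{l-generate}, the ratios of sections of $K_X+D$ generate $F$. Thus $|K_X+D|$ defines a birational map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main} and Corollary \ref{c-three}]
In Theorem \ref{t-main} and in case (2) of the corollary, $N$ is nef and $K_X+N$ is pseudo-effective. In cases (1) and (3), $K_X$ is pseudo-effective. So Theorem \ref{t-general} applies; let $m_2$ be the number it gives. In every case
$$
3N-(K_X+2N)=N-K_X
$$
is pseudo-effective. For $m'\ge m:=3m_2+1$ we can therefore take $D=m'N+L$ and $D=m'N+L-K_X$ in that theorem. The bound on the volume follows from $\vol(mN)\ge1$.
\end{proof}

\section{\bf Further remarks}

\subsection{The hypotheses}
The examples in \cite[7.1, 7.2]{B}, which are curves and weighted projective planes, exist in every characteristic and have $N+K_X$ pseudo-effective once the genus of the curve is positive. So in Theorem \ref{t-main} we can neither drop the condition on $N-K_X$ nor weaken $\epsilon$-lc to klt.

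\subsection{What is not proved}\label{ss-rem}
One expects Theorem \ref{t-main} to hold without the condition on $N+K_X$. If $l$ is any natural number for which $K_X+lN$ is pseudo-effective, then applying the theorem to $lN$ gives its conclusion for all $m'\ge lm$. So what is missing is a bound on $l$ in terms of $d,p,\epsilon$, that is, \cite[Lemma 4.11]{B} in characteristic $p$. Such a bound would in particular bound the Weil index of $\epsilon$-lc Fano varieties, and our argument does not give it.

The number $m$ is obtained by a compactness argument, so it is not explicit. We also do not show that it can be chosen independently of $p$.

\end{document}
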